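\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{crl}{Corollary}
\newtheorem{cnj}{Conjecture}
\newtheorem{prp}{Proposition}
\newtheorem{lmm}{Lemma}
\newtheorem{rmk}{Remark}
\newtheorem{dfn}{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\HH}{\mathbb H}
\newcommand{\oq}{\overline{\mathbb Q}}
\newcommand{\prn}{\mathbb R_{+}}
\newcommand{\OO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
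\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\PGL}{\mathrm{PGL}_2}
\newcommand{\Bc}{B_{\mathrm{cris}}}
\newcommand{\sums}{\sideset{}{^*}\sum}

\title{A reciprocity law for Barnes' multiple gamma functions and the periods of an arbitrary CM-field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $K$ be a CM-field, $F$ its maximal totally real subfield, and $\chi$ the quadratic character of $K/F$.
Yoshida's class invariants are built from Barnes' multiple gamma functions, and they have $p$-adic analogues.
Kashio conjectured that the ratio of the two, divided by a ratio of complex and $p$-adic CM-periods,
obeys a reciprocity law under the absolute Frobenius, up to roots of unity.
We prove the $\chi$-component of this conjecture for every $K$ and every prime of $F$ which does not split in $K$,
including the ramified primes and the primes above $2$.
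Thus, if a differential form is normalized so that its period is a product of multiple gamma values,
then its Frobenius is given exactly by the corresponding $p$-adic multiple gamma values.
In place of Fermat curves, the proof uses the two uniformizations of a Shimura curve and a linking number on a Hilbert modular variety.
\end{abstract}

\section{Introduction}

Let $F$ be a totally real field of degree $n$.
We fix embeddings $\oq\hookrightarrow\C$, $\oq\hookrightarrow\C_p$ and $\iota\colon F\hookrightarrow\oq$.
They determine a real place $\iota$ and a prime ideal $\fp$ of $F$.
Let $C_\ff$ be the narrow ray class group modulo $\ff$.
For $c\in C_\ff$, Yoshida \cite{Yo} wrote Shintani's formula in the form
\begin{align*}
\zeta'(0,c)=\sum_{\iota'\colon F\to\mathbb R}X(c,\iota'),
\end{align*}
where $X(c,\iota')$ is, apart from elementary terms, the logarithm of a product of values of Barnes' multiple gamma functions.
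When $\fp\mid\ff$ there is a $p$-adic analogue $X_p(c,\iota)$ \cite{KY1}.
Both depend on auxiliary choices. Kashio \cite{Ka1} showed that the ratio $[\exp(X(c,\iota)):\exp_p(X_p(c,\iota))]$ does not,
modulo the group $\mu_\infty$ of roots of unity.
Here $\exp_p\colon\C_p\to\C_p^\times$ is any homomorphism extending the exponential series.

This ratio is expected to describe CM-periods.
Let $W_\fp$ be the set of elements of non-negative degree in the Weil group of $F_\fp$.
Each $\tau\in W_\fp$ acts on $\Bc\overline{\Q_p}\subset B_{\mathrm{dR}}$ by $\Phi_\tau:=\varphi^{\deg\tau}\otimes\tau$,
where $\varphi$ is the absolute Frobenius and the degree is taken over $\Q_p$.
One attaches to $c$ an explicit monomial $P(c)$ in $2\pi i$ and Shimura's period symbols, together with its $p$-adic counterpart $P_p(c)$.

\begin{cnj}[\cite{Yo}, \cite{Ka2}; see also \cite{KY2}] \label{cnj}
The number $\exp(X(c,\iota))/P(c)$ is algebraic. If $\fp\mid\ff$, then
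\begin{align*}
\Gamma(c):=\frac{\exp(X(c,\iota))}{P(c)}\cdot\frac{P_p(c)}{\exp_p(X_p(c,\iota))}
\end{align*}
satisfies $\Phi_\tau(\Gamma(c))\equiv\Gamma(c_\tau c)\bmod\mu_\infty$, where $c_\tau\in C_\ff$ is the class of $\tau\in W_\fp$.
\end{cnj}

For $F=\Q$ and odd $p$, this follows from the formulas of Rohrlich and Coleman \cite{Co} on Fermat curves.
Further cases, with class fields abelian over $\Q$, are proved in \cite{Ka2}.
The part of the conjecture where $\fp$ splits concerns Gross--Stark units; on these see Dasgupta--Kakde \cite{DK}.
The part where $\iota$ splits concerns Stark units, whose algebraicity for $n=2$ was recently proved by Radchenko--Wheeler \cite{RW}.
When neither place splits, the numbers involved are no longer of a Galois-theoretic nature.
The averaged Colmez formula \cite{AGHM,YZ} belongs to this situation, but it sees only the sum over all real places and has no $p$-adic part.

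Let $K$ be a CM-field with maximal totally real subfield $F$, and let $\chi$ be the quadratic character of $K/F$.
Let $\sigma\colon K\to\oq$ extend $\iota$.
Take abelian varieties $A_1,A_2$ over $\oq$ with CM by $K$, whose types agree except that the first contains $\sigma$ and the second contains $\bar\sigma$.
Take non-zero $\sigma$-eigenvectors $\omega_i\in H^1_{\mathrm{dR}}(A_i/\oq)$ and non-zero cycles $\gamma_i\in H_1(A_i(\C),\Q)$, and put
\begin{align*}
\Omega:=\frac{\int_{\gamma_1}\omega_1}{\int_{\gamma_2}\omega_2}\in\C^\times,\qquad
\Omega_p:=\frac{\int_{p,\gamma_1}\omega_1}{\int_{p,\gamma_2}\omega_2}\in B_{\mathrm{dR}}^\times.
\end{align*}
Here $\int_p$ is defined by the comparison isomorphism of $p$-adic Hodge theory.
Hodge classes on abelian varieties over $\oq$ are compatible with the de Rham $\oq$-structures \cite{De} and with this isomorphism \cite{Bl}.
Hence the pair $(\Omega,\Omega_p)$ depends only on $K,\iota$, up to a common factor in $\oq^\times$.
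In Shimura's notation, $\Omega$ is $2\pi i\,p_K(\sigma,\sigma)^2$.
We put
\begin{align*}
X(\chi):=\sum_{c\in C_\ff}\chi(c)X(c,\iota),\quad X_p(\chi):=\sum_{c\in C_\ff}\chi(c)X_p(c,\iota),\quad L:=\sum_{c\in C_\ff}\chi(c)\zeta(0,c).
\end{align*}
The monomial $\prod_cP(c)^{\chi(c)}$ is $\Omega^L$. So the following theorem is the $\chi$-component of Conjecture \ref{cnj}.

\begin{thm} \label{main}
Let $\ff$ be divisible by $\fp$ and by the conductor of $\chi$.
Assume that no prime factor of $\ff$ splits in $K$, so that $L\in\Q^\times$.
Then $a:=\exp(X(\chi)/L)/\Omega$ is algebraic, and
\begin{align*}
\Gamma(\chi):=\frac{a\,\Omega_p}{\exp_p(X_p(\chi)/L)}\quad\text{satisfies}\quad
\Phi_\tau(\Gamma(\chi))\equiv\Gamma(\chi)^{\chi(\tau)}\bmod\mu_\infty\quad(\tau\in W_\fp).
\end{align*}
\end{thm}

The main point is that no undetermined algebraic number occurs in the reciprocity law.
In particular, one normalization serves for all primes dividing $\ff$, and $\ff$ may contain any finite set of non-split primes.

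\begin{crl} \label{crl1}
Scale $\omega_1$ so that $\Omega=\exp(X(\chi)/L)$.
Then for every $p$ and every embedding $\oq\hookrightarrow\C_p$ with $\fp\mid\ff$, we have
\begin{align*}
\Omega_p\,\Phi_\tau(\Omega_p)\equiv\exp_p(2X_p(\chi)/L)\bmod\mu_\infty\quad(\tau\in W_\fp,\ \chi(\tau)=-1).
\end{align*}
\end{crl}

For $F=\Q$ this is the $p$-adic Chowla--Selberg formula of Ogus \cite{Og} and Coleman \cite{Co}.
We also obtain monomial relations of the kind studied in \cite{Ka1}, now between gamma functions of orders $2n$ and $n$.

\begin{crl} \label{crl2}
Let $K_1\neq K_2$ be quadratic CM-extensions of $F$, and put $K_3:=K_1K_2$.
Extend $\iota$ to the maximal totally real subfield of $K_3$, and assume that the resulting prime $\fp_3$ does not split in $K_3$.
Choose moduli for the three characters $\chi_i$ as in Theorem \ref{main}. Put
\begin{align*}
Y:=2X(\chi_3)/L_3-X(\chi_1)/L_1-X(\chi_2)/L_2,
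\end{align*}
and define $Y_p$ likewise. Then $y:=\exp(Y)$ is algebraic, and $2Y_p=\log_p(y\,\tau(y))$ for $\tau\in W_{\fp_3}$ with $\chi_3(\tau)=-1$.
\end{crl}

\begin{rmk}
We do not prove Conjecture \ref{cnj} in full.
The use of CM-points in \S 3 restricts us to quadratic characters, and we do not treat the cases where $\fp$ or $\iota$ splits.
\end{rmk}

\begin{rmk}
Several ideas in the proof come from earlier work.
We extract a period from the self-intersection of CM-points, as Gross--Zagier \cite{GZ} and Yuan--Zhang \cite{YZ} do.
The matching of orbits is that of Jacquet \cite{Ja}.
CM-values of $p$-adic theta functions were related to Eisenstein series by Daas \cite{Daa},
and $p$-adically weighted intersections with the imaginary axis appear in Darmon--Pozzi--Vonk \cite{DPV}.
The smoothing of Shintani's sums is due to Cassou-Nogu\`es \cite{CN}, and the topological view of them goes back to Sczech and Nori (see \cite{BKL}).
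What we add is one element of $\OO_F^\times\otimes\Q$, defined as a linking number,
which accounts for the ambiguity of the real and the $p$-adic computation at once.
\end{rmk}

The paper is organized as follows.
In \S 2 we recall the class invariants.
In \S 3 we evaluate one rational function on a Shimura curve by both uniformizations, which leads to a real series $J_\infty$ and a $p$-adic series $J_p$.
In \S 4 we construct cycles on Hilbert modular varieties, and chains bounded by them which are adapted to a Shintani domain.
In \S 5 we use these to express $J_\infty,J_p$ by $X(\chi),X_p(\chi)$.
In \S 6 we pass to periods and finish the proofs.

\section{The class invariants $X(\chi)$, $X_p(\chi)$}

Let $\OO$ be the ring of integers of $F$, $F_+$ the group of totally positive elements, $U:=\OO^\times\cap F_+$, and $\A_f$ the ring of finite adeles.
We also write $\chi=\prod_v\chi_v$ for the idele class character. We put
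\begin{align*}
\ell_\infty(x):=\log|\iota(x)|,\qquad\ell_p(x):=\log_p\iota(x),\qquad\ell_0(x):=\mathrm{ord}_\fp\,x,
\end{align*}
and $X_\infty:=X(\chi)$, $X_p:=X_p(\chi)$, $X_0:=0$.

\begin{dfn}
For two triples indexed by $*\in\{\infty,p,0\}$, we write $A_*\sim A'_*$
if there is a single $\beta\in F^\times\otimes\Q$ with $A_*-A'_*=\ell_*(\beta)$ for all three values of $*$.
\end{dfn}

We fix a $U$-stable fan of open simplicial cones decomposing $\prn^n\subset F\otimes\mathbb R$, finite modulo $U$, whose rays are rational.
Its \emph{generators} are the primitive vectors of $\OO$ on the rays.
The union $D$ of a set of representatives of the cones modulo $U$ is a Shintani domain.

For $c\in C_\ff$, choose a fractional ideal $\fb_c$ prime to $\ff$ in the narrow class of $c$, and put
\begin{align*}
Z_c:=\{y\in D\cap F\mid y\fb_c\text{ is integral and lies in }c\}.
\end{align*}
The series $\sum_{y\in Z_c}\iota(y)^{-s}$ is a finite sum of Barnes' multiple zeta functions.
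We have $X(c,\iota)=G+W+V$ and $X_p(c,\iota)=G_p+W_p+V_p$, where the terms are as follows (\cite[\S 4]{Ka1}, \cite[\S 2.2]{Ka2}).
\begin{itemize}
\item $G$ is the derivative of this series at $s=0$, and $G_p$ is that of its $p$-adic interpolation.
\item $W=-\zeta(0,c)\ell_\infty(\pi_{\fb_c})/h$, where $h$ is the narrow class number and $\pi_\fb\in F_+$ is a chosen generator of $\fb^h$.
\item $V$ is a rational linear combination, with coefficients depending only on $n$ and $\iota$, of the derivatives at $s=0$ of
$\sum_{y\in Z_c}\bigl((\iota'(y)\iota''(y))^{-s}-\iota'(y)^{-s}-\iota''(y)^{-s}\bigr)$.
It is a $\oq$-linear combination of logarithms of algebraic numbers.
\item $W_p,V_p$ arise from $W,V$ on replacing $\log$ by $\log_p$.
\end{itemize}
The references take $\fb_c$ integral and divisible by $\ff$; one passes to that normalization by multiplying $\fb_c$ by a positive integer.
A change of $D$, $\fb_c$, $\pi_\fb$ adds $\ell_*(\beta)$ to $X_*$, with a single $\beta\in U\otimes\Q$ \cite[Lemmas 1, 4]{Ka1}.
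If we multiply $\ff$ by an inert prime $\mathfrak r\nmid\ff$, then $X_*/L$ changes by $-\ell_*(\pi_{\mathfrak r})/2h$, up to the same ambiguity \cite[Proposition 1]{Ka2}.
None of these changes affects Theorem \ref{main}.

\begin{dfn}
Let $q\neq p$ be a prime number.
A locally constant function $\phi\colon\A_f\to\Z[1/q]$ with compact support is \emph{smoothed} if, for some positive integer $M$ prime to $q$,
\begin{align*}
\sum_{i=0}^{q-1}\phi(y+iMv)=0\quad\text{for all $y$ and all generators $v$}.
\end{align*}
\end{dfn}

For fixed $M$, the operators $\Delta_v\phi(y):=\phi(y)-\phi(y+Mv)$ commute and are invertible on such functions.
We fix a smooth function $\kappa$ on $\mathbb R$ with compact support which equals $1$ near $0$.

\begin{lmm} \label{reg}
Let $\phi$ be smoothed. Let $g$ be a smooth function on $\prn^n$ with $\partial^\alpha g(y)=O(|y|^{A-|\alpha|})$ as $y\to\infty$ in $D$, for some $A$ and all $\alpha$.
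\begin{enumerate}
\item The limit $\sum^*\phi g:=\lim_{R\to\infty}\sum_{y\in D\cap F}\phi(y)g(y)\kappa(Ny/R)$ exists.
For $g=\iota'(y)^{-s'}\iota''(y)^{-s''}$ it is entire in $(s',s'')$, and may be differentiated termwise.
\item The rule $\mu_\phi(b+\fp^k\OO_\fp):=\sum^*\phi\,1_{b+\fp^k\OO_\fp}$ defines a $\Z[1/q]$-valued measure on $F_\fp$.
If $\phi$ is supported on $\fp$-units, then $\int\langle\iota(y)\rangle^{-s}d\mu_\phi$ is the $p$-adic interpolation of $\sum_{y\in D\cap F}\phi(y)\iota(y)^{-s}$.
\end{enumerate}
\end{lmm}

\begin{proof}
On each cone, sum by parts many times along each of its generators.
Every term then contains a difference of high order in the direction of the largest coordinate of $y$.
So the new series converges absolutely, uniformly in $R$ and locally uniformly in $(s',s'')$.
For $g=1$ it becomes a finite sum with value in $\Z[1/q]$.
The last assertion is Cassou-Nogu\`es' description of the interpolation \cite{CN}; see also \cite[\S 3]{Da}.
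\end{proof}

For $\phi$ supported on $\fp$-units we put $\phi[\ell_\infty]:=\sum^*\phi\,\ell_\infty$, $\phi[\ell_p]:=\int\ell_p\,d\mu_\phi$ and $\phi[\ell_0]:=0$.

\begin{lmm} \label{sing}
Let $\fa_1,\dots,\fa_h$ be fractional ideals prime to $\ff$ which represent the narrow class group.
Let $r_\fd\in\Z$ be given for finitely many fractional ideals $\fd$ prime to $\ff$ with $\chi(\fd)=1$.
Suppose that $\phi$ is smoothed and that
\begin{align*}
\phi(y)=\sum_\fd r_\fd\sum_{i\colon y\in\fa_i\fd}\chi(y\fa_i^{-1})\quad(y\in F_+),
\end{align*}
where $\chi$ is $0$ on ideals not prime to $\ff$. Then $\phi[\ell_*]\sim-(\sum_\fd r_\fd)X_*$.
\end{lmm}

\begin{proof}
For each $\fd$, take the $\fb_c$ among the ideals $(\fa_i\fd)^{-1}$. On $D$ the inner sum is then $\sum_c\chi(c)1_{Z_c}$.
So $-\phi[\ell_\infty]$ and $-\phi[\ell_p]$ are the combinations of the terms $G$ and $G_p$ with coefficients $r_\fd\chi(c)$.
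The same combination of the terms $V$ vanishes, by Lemma \ref{reg}-(1) and the chain rule.
By Baker's theorem, so does that of the terms $V_p$.
The terms $W,W_p$ are rational multiples of the logarithms of one $\fp$-adic unit of $F$.
\end{proof}

\section{Shimura curves}

Let $\Sigma$ be the set of primes dividing $\ff$, and $S$ the union of $\Sigma$ and the real places.
After adding an inert prime to $\ff$ if necessary, we assume that $|S|$ is odd.
We write $\A^S$ for the adeles outside $S$.

\subsection{A test function}

Choose integral ideals $\fa_1,\dots,\fa_h\neq\OO$ prime to $\ff$ which represent the narrow class group.
Let $\fn$ be the prime-to-$\fp$ part of $\ff\fa_1\cdots\fa_h$.
Choose a prime $\fq$ which splits in $K$ and has prime norm $q>2n+5$, with $q$ prime to $p\fn$ and to all generators of the fan.
Choose a prime $\fl=(\lambda)$ with $\lambda\in F_+$ and $\lambda\equiv1\bmod q\fn\ff$. It splits in $K$.

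Let $e\in\Q[\mathrm{PSL}_2(\mathbb F_q)]$ be the sum of the central idempotents of the cuspidal representations.
It kills every vector fixed by a non-trivial unipotent subgroup.
Let $e_-\in\Q[\PGL(\mathbb F_q)]$ be the idempotent of the character of the normalizer of the diagonal torus whose kernel is that torus.
Then $ee_-\neq0$.
Indeed, the cuspidal representation attached to a character $\vartheta$ of the non-split torus has one line fixed by the diagonal torus.
By the character table, the Weyl element acts on this line by $-\vartheta(\epsilon)$, where $\epsilon$ is the element of order $2$.
We can choose $\vartheta$ with $\vartheta^2\neq1$ and $\vartheta(\epsilon)=1$.

\begin{dfn} \label{test}
We define a $\Z$-valued function $f=\prod_{v\notin S}f_v$ on $\PGL(\A^S)$.
\begin{itemize}
\item $f_\fq$ is a positive multiple of $ee_-$, viewed as a function on $\PGL(\OO_\fq)$.
\item $f_\fl=Q(T_\fl)^2$, where $T_\fl$ is the usual spherical Hecke function and $0\neq Q\in\Z[T]$.
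We require $Q(T_\fl)$ to annihilate two homology groups of finite rank, which do not depend on $Q$.
They are named in the proofs of Proposition \ref{curve} and Lemma \ref{prim}.
\item Every other $f_v$ is the characteristic function of $\PGL(\OO_v)$.
\end{itemize}
\end{dfn}

Give $\OO_v^\times$ volume $1$. Define functions on pairs of distinct points of $\mathbb P^1(F_v)$ by
\begin{align*}
\Psi_v(g\infty,g0):=\int_{F_v^\times}f_v(g\,\mathrm{diag}(t,1))\,d^\times t,\qquad\Psi:=\prod_{v\notin S}\Psi_v.
\end{align*}
Then
\begin{align} \label{anti}
\Psi(x',x)=-\Psi(x,x'),\qquad m:=\Psi(\infty,0)>0.
\end{align}
The sign comes from $e_-$.
Positivity at $\fq$ holds because $ee_-$ is a non-zero self-adjoint idempotent.
The factor at $\fl$ is the square of the $L^2$-norm of the function obtained from $Q(T_\fl)$ by the same integration.
That function is non-zero on the geodesics at distance $\deg Q$ from the origin of the tree.

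For $\nu\in F-\{0,1\}$ we put
\begin{align*}
O(\nu):=\prod_{v\notin S}O_v(\nu),\qquad O_v(\nu):=\int_{F_v^\times}\Psi_v(1/t,\nu/t)\chi_v(t)\,d^\times t.
\end{align*}
For inert $v$, the function $\Psi_v$ detects the pairs which are distinct modulo $v$. Hence
\begin{align} \label{FL}
O_v(\nu)=
\begin{cases}
1&(\chi_v(\nu)=1\text{ and }|1-\nu|_v=\max(1,|\nu|_v)),\\
0&(\text{otherwise}).
\end{cases}
\end{align}

\begin{dfn}
Put $v_\infty:=\iota$ and $v_p:=v_0:=\fp$. We define
\begin{align*}
J_*:=\sum_\nu O(\nu)\ell_*(\nu),
\end{align*}
where $\nu$ runs over the elements of $F-\{0,1\}$ with $\chi_{v_*}(\nu)=1$ and $\chi_v(\nu)=-1$ for all other $v\in S$.
The series $J_\infty$ is ordered by decreasing $|\ell_\infty(\nu)|$.
\end{dfn}

If $O(\nu)\neq0$ and $\nu$ stays away from $1$ at every place of $S$, then $1/(1-\nu)$ lies in a compact set of adeles, hence in a finite set.
So $J_p$ converges and $J_0$ is a finite sum.
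They are $\ell_p(\Pi)$ and $\ell_0(\Pi)$ for the convergent product $\Pi:=\prod\nu^{O(\nu)}\in F_\fp^\times$.
The convergence of $J_\infty$ is part of Proposition \ref{curve}.

\subsection{Two evaluations of a rational function}

Let $B$ and $B'$ be the quaternion algebras over $F$ ramified exactly at $S-\{\iota\}$ and $S-\{\fp\}$ respectively.
Both contain $K$. Write $B=K+Kj$ and $B'=K+Kj'$, where $j,j'$ induce the complex conjugation on $K$.
We identify $B\otimes\A^S=B'\otimes\A^S=M_2(\A^S)$, compatibly with $K$,
so that $\OO_K$ is integral everywhere and diagonal at the split places.
Put $\cG:=B^\times/F^\times$, $\cG':=B'^\times/F^\times$ and $\cT:=K^\times/F^\times$.
Let $\cK\subset\prod_{v\notin S}\PGL(\OO_v)$ be the kernel of reduction modulo $\fq$.

By the theorem of \v Cerednik and Drinfeld \cite{BZ,Va}, the Shimura curve $\cX/\oq$ of level $\cK$ has two uniformizations
\begin{align*}
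\cX(\C)&=\cG\backslash(\C-\mathbb R)\times\PGL(\A^S)/\cK,\\
\cX(\C_p)&=\cG'\backslash(\C_p-F_\fp)\times\PGL(\A^S)/\cK.
\end{align*}
Both are compatible with shrinking $\cK$ and with the right action of $\PGL(\A^S)$ on the resulting tower.
The groups $\cG,\cG'$ act freely, since they have no element of order $q$.

Let $z_0,\bar z_0\in\C$ be the fixed points of $\cT$, and let $P:=[z_0,1]$ in the tower.
Write $P=[z',g]$ in the $p$-adic uniformization.
Since $\cT$ fixes $P$, the group $g\cT g^{-1}$ lies in $\cG'$ and fixes $z'$.
By the Skolem--Noether theorem we may arrange that $g\in\cT(\A^S)$.
Then $z'$ is one of the two fixed points $z_0',\bar z_0'\in\C_p$ of $\cT$, say $z_0'$.

Let $w_\infty$ be a projective coordinate with its zero at $z_0$, its pole at $\bar z_0$, and $w_\infty\circ j=1/w_\infty$.
Define $w_p$ in the same way from $z_0',\bar z_0',j'$.
Let $K^1_\Q\subset\oq^\times$ be the group of numbers some positive power of which has the form $\sigma(k/\bar k)$, $k\in K^\times$.
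The quotients of $\C^\times$ and $\C_p^\times$ by $K^1_\Q$ are uniquely divisible.

\begin{prp} \label{curve}
The series $J_\infty$ converges.
Let $\omega\neq0$ be a cotangent vector of $\cX$ at $P$, defined over $\oq$, and put $d:=2^{3-|S|}mL$.
Then there is $\alpha\in\oq^\times$ with
\begin{align*}
\alpha\equiv\exp(J_\infty)\,(\omega/dw_\infty)^{-d}\ \text{ in }\C^\times/K^1_\Q,\qquad
\alpha\equiv\Pi\,(\omega/dw_p)^{-d}\ \text{ in }\C_p^\times/K^1_\Q.
\end{align*}
\end{prp}

\begin{proof}
Give the maximal compact subgroup of $\cT(\A^S)$ volume $1$, and put $[\cT]:=\cT\backslash\cT(\A^S)$.
If $r$ primes ramify in $K/F$, the class number formula gives
\begin{align*}
\mathrm{vol}[\cT]=\frac{2^{-r}h_K}{h_F\,[\OO_K^\times:\OO^\times]}=2^{1-n-r}L(0,\chi)=2^{1-|S|}L.
\end{align*}
So $d=4m\,\mathrm{vol}[\cT]$. Consider the divisor with rational coefficients
\begin{align*}
Z:=\int_{[\cT]}(Pt-Pj^{-1}t)\,dt.
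\end{align*}
Since $j'j^{-1}\in\cT(\A^S)$, in either uniformization we have $Z=\int([z,t]-[\bar z,t])\,dt$, with $z=z_0$ or $z_0'$.
The $p$-adic description shows that $Z$ has degree $0$ on each component.
Let $Z_f$ be the image of $Z$ under the Hecke operator $f$. Its pull-back to the sheet indexed by $t_1$ is
\begin{align} \label{pull}
\int_{[\cT]}\sum_\gamma f(t_1^{-1}\gamma t_2)\bigl((\gamma z)-(\gamma\bar z)\bigr)\,dt_2\qquad(\gamma\in\cG\text{ or }\cG').
\end{align}

In the $p$-adic case, (\ref{pull}) is the divisor of a convergent theta product \cite{MD}, after clearing denominators.
The automorphy factor of such a product is a character of the first homology group of the dual graph of $\cX$ at $\fp$,
and it depends Hecke-equivariantly on the divisor from which the product is formed.
We require $Q(T_\fl)$ to annihilate this group.
Then the product is a rational function. So $Z_f=\mathrm{div}\,\xi$, where $\xi$ is a rational power of a function on $\cX$ over $\oq$.

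Put $\alpha:=\xi(Z)$.
At a zero or a pole of $\xi$ we take the leading coefficient, with respect to a local parameter whose differential is a Hecke translate of $\omega$.
Two translates at the same point differ by an element of $K^1_\Q$.
Multiplying $\xi$ by a locally constant function does not change $\alpha$.

We compute $\alpha$ by the theta product. An element $\gamma=k_1+k_2j'$ with $k_1k_2\neq0$ contributes the cross-ratio
\begin{align*}
\nu(\gamma):=w_p(\gamma z_0')/w_p(\gamma\bar z_0')=j'^2k_2\bar k_2/(k_1\bar k_1).
\end{align*}
The group $\cT\times\cT$ acts freely on these $\gamma$.
By Hilbert's Theorem 90 and the Hasse norm theorem, the orbits correspond to the $\nu\in F-\{0,1\}$ with $\chi_v(\nu)=-1$ exactly for $v\in S-\{\fp\}$.
The exponent of $\nu$ is $\iint_{\cT(\A^S)^2}f(t_1^{-1}\gamma t_2)\,dt_1dt_2$.
Its factor at $v$ is $O_v(\nu)$, by definition if $v$ splits and by (\ref{FL}) if $v$ is inert.
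So these elements contribute $\Pi$.
The elements of $\cT$ contribute $(dw_p/\omega)^2$ with total exponent $m\,\mathrm{vol}[\cT]$.
By (\ref{anti}), those of $\cT j'$ contribute $(dw_p/\omega)^{-2}$ with total exponent $-m\,\mathrm{vol}[\cT]$.
This proves the second formula.

Over $\C$, let $\delta$ denote the hyperbolic distance.
Up to a locally constant function, $\log|\xi|$ is the limit as $s\downarrow1$ of the sum of $-Q_{s-1}(\cosh\delta(\cdot,x))$ over the points $x$ of (\ref{pull}) in the same half-plane.
Here $Q_{s-1}$ is Legendre's function, and $-Q_0(\cosh\delta)=\log\tanh(\delta/2)$.
A cocompact Fuchsian group has $Ce^\rho+O(e^{(1-\epsilon)\rho})$ orbit points in a disc of radius $\rho$, with $C$ independent of the orbit.
The main terms cancel because $Z_f$ has degree $0$ on each component.
By partial summation, the series at $s=1$, ordered by distance, therefore converges to this limit.

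We have $|\iota(\nu(\gamma))|=\tanh^2(\delta(z_0,\gamma z_0)/2)$ if $\gamma$ preserves the half-planes,
and $|\iota(\nu(\gamma))|^{-1}=\tanh^2(\delta(z_0,\gamma\bar z_0)/2)$ otherwise.
In both cases $\gamma$ contributes $\ell_\infty(\nu(\gamma))$ to $\log|\xi(Z)|$.
So the same unfolding shows that $J_\infty$ converges, and that $|\xi(Z)|=\exp(J_\infty)$ when the local parameters are $w_\infty$ and $1/w_\infty$.
The involution $[z,g]\mapsto[\bar z,g]$ changes the signs of $Z$ and $Z_f$, and carries each of these parameters to the conjugate of the other.
So this value of $\xi(Z)$ is real. Passing to the parameters given by $\omega$, we get the first formula.
\end{proof}

\section{Cycles on Hilbert modular varieties}

Let $\HH$ be the upper half-plane. The group $\PGL(F)$ acts on $\HH^n$, anti-holomorphically at the places where the determinant is negative.
All chains below are locally finite and semialgebraic.
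For $x\neq x'$ in $\mathbb P^1(F)$, let $[x,x']\subset\HH^n$ be the product over the real places of the geodesics from $x'$ to $x$.
Define a measure on $\A_f^\times$ by
\begin{align*}
\fm_{x,x'}:=\bigotimes_{v\in\Sigma}(\delta_x-\delta_{x'})\otimes\bigotimes_{v\notin S}\Psi_v(x/t_v,x'/t_v)\,d^\times t_v,
\end{align*}
where $\delta_x$ is the Dirac measure and $\delta_0=\delta_\infty=0$.
Let $\mathfrak A\subset\A_f^\times$ be the set of ideles whose ideal is one of the $\fa_i$.

Let $k\geq\mathrm{ord}_\fp\ff$ run over the integers for which $\fp^k=(\pi)$ with $\pi\in F_+$, $\pi\equiv1\bmod q\fn$.
For $b\in(\OO/\fp^k)^\times$ we put
\begin{align*}
\cC_b:=\sum_{x\neq x'}\Bigl(\int_{t\in\mathfrak A,\ t_\fp\equiv b}\chi(t)\,d\fm_{x,x'}\Bigr)[x,x'],\qquad\cC:=\sum_b\cC_b.
\end{align*}
These are $n$-cycles with integer coefficients. The cycle $\cC$ does not depend on $k$, and $u\cC_b=\cC_{ub}$ for $u\in U$.
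By (\ref{anti}) and the parity of $|S|$, the pairs $(x,x')$ and $(x',x)$ contribute equally.

\subsection{Neighborhoods of the cusps}

We call $g\in\PGL(F)$ a \emph{chart} if $g\in\PGL(\OO_v)$ for all $v\mid q$.
The pairs occurring in $g\cC_b$ are uniformly separated at the finite places.
By the product formula, $|N(x-x')|$ is bounded on those with $x,x'\neq\infty$.
So on a horoball $\{N(\mathrm{Im}\,z)\gg0\}$ we have, in the coordinates $(\mathrm{Re}\,z,\mathrm{Im}\,z)$,
\begin{align} \label{vert}
g\cC_b=\Bigl(\sum_{y\in F}\phi(y)\,(y)\Bigr)\times\prn^n.
\end{align}
The $\fq$-factor of $\phi$ is a function on $\OO_\fq/\fq$ with sum $0$, by the choice of $e$.
Its other factors above $q$ are the functions $1_{\OO_v}$. Hence $\phi$ is smoothed.

For a cone $C$ of the fan with generators $v_1,\dots,v_r$, we define a periodic $r$-chain in $\mathbb R^n$ by
\begin{align*}
P_C:=\sum_{y\in F}(\Delta_{v_1}^{-1}\cdots\Delta_{v_r}^{-1}\phi)(y)\,\bigl(y-[0,M]v_1-\dots-[0,M]v_r\bigr).
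\end{align*}
It does not depend on $M$, since it is the Abel sum of $\sum_y\phi(y)(y-C)$.
Its boundary is the signed sum of the $P_{C'}$ over the facets $C'$ of $C$, where $P_{\{0\}}=\sum\phi(y)(y)$.
Let $C^*\subset\prn^n$ be the cone over the closed dual cell of $C$ in the barycentric subdivision.
It lies in the open star of $C$, and its boundary is the signed sum of the duals of the cones having $C$ as a facet.
The duals of the rays tile $\prn^n$. Hence, with the usual signs of a double complex,
\begin{align*}
\cW(\phi):=\sum_{C\neq\{0\}}\pm P_C\times C^*
\end{align*}
has boundary (\ref{vert}). This construction is linear in $\phi$, and it commutes with the maps $z\mapsto uz+y$ ($u\in U$, $y\in F$).

\begin{dfn}
A chain $\cW$ is \emph{standard in the chart} $g$ if $g\cW=\cW(\phi)$ on a horoball at $\infty$, for some smoothed $\phi$.
\end{dfn}

\subsection{Bounding chains}

Let $Y$ be the quotient of $\HH^n$ by a torsion-free congruence group.
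Then $H^{n-1}(Y,\C)$ is spanned by $\mathrm{SL}_2(\mathbb R)^n$-invariant forms,
and the cohomology of a cusp neighborhood is spanned by forms invariant under all real translations \cite[Chap.\ III]{Fr}.
Suppose that the group is the kernel of reduction modulo $\fq$ in a group of level prime to $\fq$.
Then $e$ acts, and it kills all these classes. So
\begin{align} \label{van}
eH^*(\partial Y,\Q)=0,\qquad eH^{n-1}(Y,\partial';\Q)=0
\end{align}
for every $\mathrm{PSL}_2(\mathbb F_q)$-stable union $\partial'$ of cusp neighborhoods.

Let $s$ be the chart $x\mapsto1/x$. We write $\Gamma(\fb)$ for the principal congruence subgroup of level $\fb$ in $\mathrm{PSL}_2(\OO)$.

\begin{lmm} \label{prim}
There are chains $\cW_b$ with $\partial\cW_b=\cC_b$ which have the following properties.
\begin{enumerate}
\item $\cW_b$ is standard in the charts $1$ and $s$, and $u\cW_b=\cW_{ub}$ for $u\in U$.
\item The coefficients lie in $N_0^{-1}\Z[1/q]$, with $N_0$ independent of $k$ and $b$.
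\item $\cW:=\sum_b\cW_b$ is invariant under $\Gamma(\fn\fp^k\fq)$, and $e\cW=\cW$.
It is standard in the charts $\gamma,s\gamma$ for $\gamma\in\Gamma(\fn\fp^k)$, and near every cusp it is a finite sum of standard chains.
\end{enumerate}
\end{lmm}

\begin{proof}
Take representatives $b\in q\fn$.
The coefficient of $[x,x']$ in $\cC_b$ is $\chi_\fp(b)\,m'(x,x')(1_I(x)-1_I(x'))$, where $I=b+\fp^k\OO_\fp$ and $m'$ is independent of $b,k$.
Let $\cC^k$ be the cycle with coefficients $m'(x,x')(1_I(x)-1_I(x'))$ for $I=\fp^k\OO_\fp$. Here we allow $k=0$.
Then $\cC_b$ is $\chi_\fp(b)$ times the translate of $\cC^k$ by $b$, and $u\cC^k=\chi_\fp(u)\cC^k$ for $u\in U$.

Let $\Gamma^k\subset\PGL(F)$ consist of the elements with totally positive determinant which preserve the ball $\fp^k\OO_\fp$,
lie in $\PGL(\OO_v)$ for $v\neq\fp$, and are trivial modulo $\fn$.
Let $Y^k$ be the quotient of $\HH^n$ by the kernel of reduction modulo $\fq$ in $\Gamma^k$.
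Then $\cC^k$ descends to $Y^k$, and $e\cC^k=\cC^k$.
The map $z\mapsto\pi z$ identifies $(Y^0,\cC^0)$ with $(Y^k,\cC^k)$.

The double coset of $\mathrm{diag}(\lambda,1)$ defines the correspondence $T_\fl$ on $Y^0$.
We require $Q(T_\fl)$ to annihilate the Borel--Moore homology $H_n^{\mathrm{BM}}(Y^0,\Q)$.
By Definition \ref{test}, $\cC^0$ is the image of a cycle under $Q(T_\fl)^2$. So $\cC^k$ vanishes in $H_n^{\mathrm{BM}}(Y^k,\Q)$.

Choose one chart for each $U\Gamma^k$-orbit of cusps.
We take $1$ at $\infty$, and $x\mapsto1/(x+b)$ at the cusps $-b$. These choices are consistent.
First, $-b$ and $\infty$ are inequivalent, since the group is diagonal modulo $\fn$.
Second, suppose that an element of the group sends $-b$ to $-b'$. Then the two charts differ by an affine map.
Its multiplier is totally positive and is a unit outside $\fp$.
It is also a unit at $\fp$, because the map sends $b^{-1}+\fp^k\OO_\fp$ onto $b'^{-1}+\fp^k\OO_\fp$.
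The stabilizer of a cusp has multipliers in $U$ as well.
So \S 4.1 gives a chain bounded by $\cC^k$ near all cusps, by an equivariant construction.

Cut this chain off along an invariant family of horoballs, and subtract its boundary from $\cC^k$.
We get a compact cycle on $Y^k$ with coefficients in $\Z[1/q]$, fixed by $e$.
Its rational class comes from $H_n(\partial Y^k,\Q)$, so it vanishes by (\ref{van}).
The torsion of $H_n(Y^k,\Z)\cong H_n(Y^0,\Z)$ is finite and independent of $k$.
Hence the cycle bounds a compact chain with bounded denominators.
Adding the two chains, we obtain $\cW^k$ with $\partial\cW^k=\cC^k$, standard in the chosen charts.

Apply $e$, and average over a fixed finite quotient of $U$ so that $u\cW^k=\chi_\fp(u)\cW^k$.
This preserves the properties already obtained.
Finally let $\cW_b$ be $\chi_\fp(b)$ times the translate of $\cW^k$ by $b$.
\end{proof}

\section{The series $J_\infty$, $J_p$ and the class invariants}

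The purpose of this section is to prove the following.

\begin{prp} \label{key}
We have $J_*\sim2^{3-|S|}mX_*$.
\end{prp}

\subsection{A linking number}

For $\theta\in\prn^n$ put $R_\theta:=\{y(1+i\theta)\mid y\in\prn^n\}\subset\HH^n$. It is stable under $F_+$ and $s$. The set
\begin{align*}
\cD:=\{z\mid N|z|\geq1,\ \mathrm{Re}\,z\in D\}\cup\{z\mid N|z|<1,\ \mathrm{Re}(1/z)\in D\}
\end{align*}
is a fundamental domain for $U$ on $\bigcup_\theta R_\theta$.
Define $\varepsilon(z)\in U$ and $\varepsilon(z,t)\in F_+$ by
\begin{align*}
z\in\varepsilon(z)\cD,\qquad(z,t)\in\varepsilon(z,t)(\cD\times\mathfrak A)\quad(t\in\A_f^\times).
\end{align*}
We use the $U$-invariant cut-off function $\kappa_R(z):=\kappa(N\mathrm{Re}\,z/R)\,\kappa(N\mathrm{Re}(1/z)/R)$.

Let $\cW'$ be one of the chains $\cW_b,\cW$. For almost all $\theta$, the intersection $c:=\cW'\cap R_\theta$ is a $1$-chain.
We orient it so that $\partial c=\partial\cW'\cap R_\theta$.
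At each real place, a geodesic from $x'$ to $x$ counts $+1$ where it leaves the region above the ray, and $-1$ where it enters that region.
Put
\begin{align*}
E(\cW'):=\partial(c|_\cD)-(\partial c)|_\cD.
\end{align*}
Let $\Theta$ be an open set so close to $(1,\dots,1)$ that $\theta^{-1}C^*$ lies in the open star of $C$, for all $C$ and all $\theta\in\Theta$.
We write $\langle\ \rangle$ for the average over $\theta$ against a smooth probability density with compact support.

\begin{lmm} \label{stokes}
For $\theta\in\Theta$ the $0$-chain $E(\cW')$ is finite. For $g=1$ or $g=\log|z_\iota|$, and any density on $\Theta$, we have
\begin{align*}
\lim_{R\to\infty}\Bigl\langle\sum_{z\in\cD}(\partial c)(z)\,\kappa_R(z)g(z)+\sum_zE(\cW')(z)\,g(z)-\int_{c|_\cD}\kappa_R\,dg\Bigr\rangle=0.
\end{align*}
\end{lmm}

\begin{proof}
The chart $s$ exchanges the two ends of $R_\theta/U$, so we consider only the end at $\infty$.
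There, in the coordinate $y=\mathrm{Re}\,z$, we have $c=\sum\pm P_C\cap\theta^{-1}C^*$.
A segment of the term indexed by $C$ is parallel to $C$, and lies with its endpoints in the open star of $C$.
Inside this star, each open cone of the fan is locally invariant under translations parallel to $C$.
So the segment lies in a single open cone, and $E(\cW')$ has no points near the end.

By Stokes' formula, it remains to show that $\langle\int_{c|_\cD}g\,d\kappa_R\rangle\to0$.
The average of $\theta^{-1}C^*$ against a smooth function of $\theta$ is a smooth homogeneous form supported in a closed subcone of the star.
So we must estimate finitely many integrals, over $P_C\cap D$, of smooth forms supported where $|y|\asymp R^{1/n}$.
Their derivatives of order $i$ are $O(R^{-i/n}\log R)$.
Let $v$ be a generator of $C$. For every $i$, the chain $P_C$ is an $i$-th difference along $Mv$ of a periodic chain, and $D$ is invariant along $v$ near the support.
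Summation by parts gives the bound $O(R^{1-i/n}\log R)$.
\end{proof}

Since $\cW$ is $U$-invariant, we have $\sum_{u\in U}uE(\cW)=0$. We put
\begin{align*}
\beta_0:=\prod_z\varepsilon(z)^{E(\cW)(z)}\in U\otimes\Q.
\end{align*}
This is the linking number of $\cC$ with the walls of $\cD\cap R_\theta$.

\begin{lmm} \label{link}
For almost all $\theta\in\Theta$, the element $\beta_0$ does not depend on $k$.
\end{lmm}

\begin{proof}
Let $k'<k$. The difference of the two chains $\cW$ is a cycle on $Y=\Gamma(\fn\fp^k\fq)\backslash\HH^n$, fixed by $e$.
It vanishes on a neighborhood $\partial'$ of the $\Gamma(\fn\fp^k)$-orbits of $0$ and $\infty$.
By (\ref{van}), its dual class in $H^{n-1}(Y,\partial';\Q)$ is zero.
So its intersection with $R_\theta$, which is a compact $1$-cycle on $R_\theta/U$, vanishes in $H_1(R_\theta/U,\Q)=U\otimes\Q$.
The class of this $1$-cycle is the quotient of the two elements $\beta_0$.
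\end{proof}

We call a pair $(x,x')$ \emph{regular} if $x,x'\in F^\times$, and then we put $\nu:=x'/x$.
The other pairs are \emph{singular}.
We fix representatives of the regular pairs modulo $F_+$, and put, in additive notation,
\begin{align*}
\beta_1:=\sum_{(x,x')/F_+}\ \sum_{z\in[x,x']\cap R_\theta}\pm\int_{\A_f^\times}\chi(t)\,\varepsilon(z,t)\,d\fm_{x,x'}\in F^\times\otimes\Q.
\end{align*}
This sum is finite.
Indeed, the intersection is empty if $\nu$ is close to $1$ at a real place,
the integral vanishes if $\nu$ is close to $1$ at a place of $\Sigma$,
and the support of $\Psi$ bounds $1/(1-\nu)$ at the remaining places.
We shrink $\Theta$ so that $\beta_0$ and $\beta_1$ are constant on it.
This is possible because each is determined by a bounded semialgebraic configuration.

We will use the following computation twice.
The factor of $\int\chi\,d\fm_{x,x'}$ at $v$ is $\chi_v(x)O_v(\nu)$ for $v\notin S$, and $\chi_v(x)(1-\chi_v(\nu))$ for $v\in\Sigma$.
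The product of the $\chi_v(x)$ over the finite places is the sign of $Nx$.
At a real place $v$, the signed number of intersection points is $1_{x>0}-1_{x'>0}$.
Multiply this by the sign of $x$ at $v$ and sum over the two signs. The result is again $1-\chi_v(\nu)$.
Finally, the product formula and (\ref{FL}) give
\begin{align} \label{incoh}
O(\nu)=0\quad\text{if $\chi_v(\nu)=-1$ for all $v\in S$},
\end{align}
because $|S|$ is odd.

Next we consider the singular pairs. The pairs $(0,\infty),(\infty,0)$ do not occur in $\cC_b$.
For $y\in F_+$, the cycles $[y,\infty]$ and $[1/y,0]$ meet $R_\theta$ once and positively,
at the points with $\mathrm{Re}\,z=y$ and $\mathrm{Re}(1/z)=y$ respectively. For other $y$ they do not meet $R_\theta$.
Let $\phi_\infty(y)$ and $\phi_0(y)$ be their coefficients in $\cC$, counting both orderings.
These functions have the form required in Lemma \ref{sing}, for the ideals $\fa_i$ and $\fa_i^{-1}$ respectively, with $\fd$ supported at $\fq\fl$.
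The sums $\sum r_\fd$ are $2\Psi(0,\infty)=-2m$ and $2\Psi(\infty,0)=2m$. Hence
\begin{align} \label{Y}
H_*:=\phi_\infty[\ell_*]-\phi_0[\ell_*]\sim4mX_*.
\end{align}
Apart from finitely many $U$-orbits of $y$, the intersection point lies in $\cD$ exactly when $y\in D$.
We shrink $\Theta$ once more, so that the exceptional representatives do not depend on $\theta$.
Then summing over $\cD$ instead of $D$ replaces $H_*$ by $H_*+\ell_*(\beta_2)$, with one $\beta_2\in U$.

By (\ref{Y}), Proposition \ref{key} follows from the three identities
\begin{align} \label{goal}
-2^{|S|-1}J_*+H_*+\ell_*(\beta_0\beta_2/\beta_1)=0\qquad(*=\infty,p,0).
\end{align}

\subsection{The $p$-adic case}

Fix $k$, and choose a density supported where all the degrees of the $E(\cW_b)$ are constant.
By Lemma \ref{stokes} with $g=1$, the regularized number $n_b$ of points of $\cC_b\cap R_\theta$ in $\cD$ is $-\deg E(\cW_b)$.
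Consider the $0$-chain $\sum_bE(\cW_b)\times\{b\}$. The sum of its $U$-translates is zero.
The function $\ell_p(b)-\ell_p(\varepsilon(z))$ is $U$-invariant up to an error which tends to $0$ uniformly as $k\to\infty$.
By Lemma \ref{prim}-(2) and Lemma \ref{link}, it follows that
\begin{align*}
\lim_{k\to\infty}\sum_bn_b\,\ell_p(b)=-\ell_p(\beta_0).
\end{align*}

The singular pairs contribute Riemann sums for the measures of Lemma \ref{reg}. Their limit is $H_p+\ell_p(\beta_2)$.
For the regular pairs we unfold the fundamental domain $\cD\times\mathfrak A$ of $F_+$. The limit is
\begin{align} \label{unf}
\sum_{(x,x')/F_+}\ \sum_{z\in[x,x']\cap R_\theta}\pm\int_{\A_f^\times}\chi(t)\bigl(\ell_p(t_\fp)-\ell_p(\varepsilon(z,t))\bigr)\,d\fm_{x,x'}.
\end{align}
The second term in the integrand gives $-\ell_p(\beta_1)$.
For the first term we use the computation in \S 5.1, with the factor $1-\chi_\fp(\nu)$ replaced by $\ell_p(x)-\chi_\fp(\nu)\ell_p(x')$.
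Only the $\nu$ with $\chi_v(\nu)=-1$ for all $v\in S-\{\fp\}$ survive.
By (\ref{incoh}) we may assume that $\chi_\fp(\nu)=1$, and then the new factor is $-\ell_p(\nu)$.
So the first term gives $-2^{|S|-1}J_p$. This proves (\ref{goal}) for $*=p$.

With $\ell_0$ in place of $\ell_p$, the integrand of (\ref{unf}) vanishes identically.
So $-2^{|S|-1}J_0-\ell_0(\beta_1)=0$, which is (\ref{goal}) for $*=0$.

\subsection{The Archimedean case}

Put $g:=\log|z_\iota|$. We use product densities. The factors at the places other than $\iota$ are fixed, and $\mu$ denotes the factor at $\iota$. Put
\begin{align*}
I(\mu):=\lim_{R\to\infty}\Bigl\langle\int_{(\cW\cap R_\theta)/U}\kappa_R\,dg\Bigr\rangle.
\end{align*}

For a smooth $(n+1)$-form $\eta$ on $\HH^n$ with compact support, consider the function $F_\eta(\gamma):=\int_\cW\gamma_*\eta$ on $\mathrm{PSL}_2(\mathbb R)^n$.
By Lemma \ref{prim}-(3), it is smooth, automorphic and of uniform moderate growth.
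Its constant terms vanish because $e\cW=\cW$.
So it decreases rapidly at the cusps together with its derivatives, uniformly for $\eta$ in a bounded family.
Hence $I(\mu)$ exists for every $\mu$, and the terms containing $d\kappa_R$ in the next argument tend to $0$.

Let $\theta_\iota=\tan\vartheta$, and let $\iota(x),\iota(x')>0$. Put $l:=|\ell_\infty(\nu)|/2$.
The geodesic at $\iota$ meets the ray where $|z_\iota|=\sqrt{\iota(xx')}\,e^{\pm l'}$, with $\cosh l'=\cos\vartheta\cosh l$.
We put $l':=0$ if they do not meet. The signed sum of $g$ over these points is $-(l'/l)\,\ell_\infty(\nu)$.
Let $J(\mu)$ be the finite sum obtained from $J_\infty$ by inserting the weights $\langle l'/l\rangle$.

\begin{lmm} \label{homot}
There is a constant $c_0$ such that, for every $\mu$,
\begin{align*}
-2^{|S|-1}J(\mu)+H_\infty+c_0\langle\log(1+\theta_\iota^2)\rangle+\ell_\infty(\beta_0\beta_2/\beta_1)=I(\mu).
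\end{align*}
\end{lmm}

\begin{proof}
First let the density be supported in $\Theta$, and apply Lemma \ref{stokes}.
Since $g-\ell_\infty\circ\varepsilon$ is $U$-invariant, $E(\cW)$ contributes $\ell_\infty(\beta_0)$.
At the singular points we have $g=\pm(\ell_\infty(y)+\frac12\log(1+\theta_\iota^2))$.
They contribute $H_\infty+\ell_\infty(\beta_2)$ and the term with $c_0$.
We unfold the regular pairs as in (\ref{unf}), with $g(z)$ in place of $\ell_p(t_\fp)$.
By \S 5.1 and (\ref{incoh}), they contribute $-\ell_\infty(\beta_1)-2^{|S|-1}J(\mu)$.

To pass to another $\mu$, move $\theta_\iota$ along an interval.
Apply Stokes' formula to the $U$-invariant form $\kappa_R\,dg$ on the $2$-chain swept out by $(\cW\cap R_\theta)/U$, and average over the endpoints.
We find that the change of $I(\mu)$ is the integral of $dg$ along the arcs swept out by $\cC\cap R_\theta$.
This integral is the change of the left-hand side.
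\end{proof}

\begin{lmm} \label{mix}
There are densities $\mu_r$, supported where $\theta_\iota\asymp r$, such that $I(\mu_r)\to0$ as $r\to0$.
\end{lmm}

\begin{proof}
Let $\mathsf A=\prn^n$ be the diagonal group, and $U'\subset U$ a subgroup of finite index contained in $\Gamma(\fn\fp^k\fq)$.
By rapid decrease, the functional $\Lambda(F_\eta):=\int_{U'\backslash\mathsf A}F_\eta$ is continuous on cuspidal functions for some $L^2$-Sobolev norm.

Take $\eta$ to be a product over the real places.
At $\iota$ we take a non-negative $2$-form of mass $1$.
At each other place we take a $1$-form whose integral over all dilations is the fixed density in $\theta$.
Let $\rho$ be a smooth probability density on the affine group at $\iota$, supported close to $z\mapsto z+1$.
Let $\mathsf a_r$ be the dilation by $r$ at $\iota$.
Integrating $(\rho\,\mathsf a_r)_*\eta_\iota$ over all dilations gives a form $\pm\mu_r(\theta_\iota)\,d\theta_\iota\wedge dg$,
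where $\mu_r$ is a probability density supported where $\theta_\iota\asymp r$.
So $I(\mu_r)$ is a constant multiple of $\Lambda(F_r)$, where $F_r:=\varpi(\rho)\varpi(\mathsf a_r)F_\eta$ and $\varpi$ is right translation.

The $F_r$ are bounded in every Sobolev norm as $r\to0$.
Indeed, the derivatives along the affine group can be moved onto $\rho$.
The derivative along the opposite unipotent subgroup gains a factor $r$ when moved past $\mathsf a_r$.
The derivatives at the other places commute with both operators.
On the other hand, no non-zero cuspidal vector is fixed by the factor $\mathrm{PSL}_2(\mathbb R)$ at $\iota$, since the lattice is irreducible.
So $F_r\to0$ weakly in $L^2$ by the Howe--Moore theorem.
Hence $F_r\to0$ weakly in each Sobolev space, and $\Lambda(F_r)\to0$.
\end{proof}

The weight $l'/l$ lies in $[0,1]$ and tends to $1$ as $\vartheta\to0$.
It is non-decreasing in $l$, because $dl'/dl=\tanh l/\tanh l'\geq1$ where $l'>0$.
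The series $J_\infty$ converges in the order of decreasing $l$, so $J(\mu_r)\to J_\infty$ by partial summation.
Lemmas \ref{homot} and \ref{mix} now give (\ref{goal}) for $*=\infty$. This completes the proof of Proposition \ref{key}. \qed

\section{CM-periods and the reciprocity law}

We recall the moduli description from which the uniformizations of $\cX$ are derived \cite{BZ}, \cite[Chap.\ 5, 6]{RZ}.
Let $F'$ be the composite of $F$ and an imaginary quadratic field, not contained in $K$, in which $p$ splits.
A finite \'etale cover over $\oq$ of the component of $\cX$ containing $P$ is a component of a unitary Shimura curve.
It carries an abelian scheme $\mathcal A$ with an action of $B\otimes_FF'$.
Let $\mathcal V\subset H^1_{\mathrm{dR}}(\mathcal A)$ be the summand of rank $2$ cut out by a minimal idempotent over $\oq$, lying above an extension $\iota'$ of $\iota$ to $F'$.
We use the following facts.
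\begin{itemize}
\item $H^1(\mathcal A_z,\Q)$ is free of rank $1$ over $B\otimes F'$, and its commutant is a second copy of $B\otimes F'$.
The Hodge structure acts on this second $B$ through the stabilizer of $z$ at $\iota$, and trivially at the other real places.
The coordinate $z\in\C-\mathbb R$ is the $B^\times$-equivariant period map of the Hodge line in $\mathcal V$.
\item Over $\C_p-F_\fp$, the reduction of $\mathcal A$ is identified up to isogeny with a fixed abelian variety,
whose algebra of $B\otimes F'$-linear endomorphisms is $B'\otimes F'$.
The coordinate $z\in\C_p-F_\fp$ is the $B'^\times$-equivariant period map for the resulting horizontal trivialization of $\mathcal V$.
\end{itemize}

\begin{prp} \label{per}
Let $\omega$ be as in Proposition \ref{curve}.
There is a unit $t$ of $\Bc\overline{\Q_p}$, with $\Phi_\tau(t)=\pm t^{\chi(\tau)}$ for $\tau\in W_\fp$,
such that $(\omega/dw_\infty,\ t\,\omega/dw_p)$ is a $\oq^\times$-multiple of $(\Omega,\Omega_p)$.
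\end{prp}

\begin{proof}
The field $K$ acts on $\mathcal A_P$, and it splits $\mathcal V_P$ into the Hodge line $\mathcal V_0$ and a second eigenline $\mathcal V_1$.
The Kodaira--Spencer map identifies the cotangent line at $P$ with $\mathrm{Hom}(\mathcal V_1,\mathcal V_0)$, over $\oq$.
The element $j$ acts on Betti cohomology and $j'$ acts on crystalline cohomology. Both exchange the two lines.
Let $j^+,j'^+$ be their components $\mathcal V_1\to\mathcal V_0$.
By the two facts above, the normalizations of $w_\infty,w_p$ mean that
\begin{align*}
dw_\infty=\pm j^+/\sqrt{\iota(j^2)},\qquad dw_p=\pm j'^+/\sqrt{\iota(j'^2)}.
\end{align*}

The subspace $Kj\subset\mathrm{End}\,H^1(\mathcal A_P,\Q)$ is a Hodge structure of rank $1$ over $K$.
After conjugating the action of $K$ if necessary, it has type $(1,-1)$ at $\sigma$, type $(-1,1)$ at $\bar\sigma$, and type $(0,0)$ elsewhere.
So it is isomorphic to $H^1(A_1)\otimes_KH^1(A_2)^\vee$.
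Its $\sigma$-component is $\mathrm{Hom}(\mathcal V_1,\mathcal V_0)$, in which $dw_\infty$ is a Betti vector over $\oq$ and $\omega$ is a de Rham vector over $\oq$.
By \cite{De,Bl}, the quotients $\omega/dw_\infty$ under the complex and the $p$-adic comparison isomorphisms form a $\oq^\times$-multiple of $(\Omega,\Omega_p)$.
So we must take $t:=dw_p/dw_\infty$, computed under the $p$-adic comparison.

The endomorphism $x:=j'j^{-1}$ of $H^1(\mathcal A_P,\Q)\otimes\Bc$ commutes with $B\otimes F'$, with $K$, and with the Frobenius.
Hence $x\in(KF'\otimes_\Q\Bc)^{\varphi=1}$.
Let $x_0,x_1$ be its eigenvalues on $\mathcal V_0,\mathcal V_1$. They are its images under the two embeddings of $KF'$ above $\iota'$.
An element $\tau\in W_\fp$ fixes $\iota'$, and it exchanges these embeddings exactly when $\chi(\tau)=-1$.
So $\Phi_\tau$ permutes $x_0,x_1$ in the same way.
Taking determinants on $\mathcal V_P$, we get $x_0x_1=\iota(j'^2/j^2)$.
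Since $t=\pm x_0\sqrt{\iota(j^2/j'^2)}$, the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{key}, there is $\beta\in F^\times\otimes\Q$ with $J_*=dX_*/L+\ell_*(\beta)$ for $*=\infty,p,0$.
An element of $\C_p^\times$ is determined modulo $\mu_\infty$ by its logarithm and its valuation. So
\begin{align*}
\exp(J_\infty)\equiv\iota(\beta)\exp(dX(\chi)/L),\qquad\Pi\equiv\iota(\beta)\exp_p(dX_p(\chi)/L)\mod\mu_\infty.
\end{align*}
We multiply $\omega$ by the algebraic number $(\alpha/\iota(\beta))^{1/d}$. Then Proposition \ref{curve} gives
\begin{align*}
\omega/dw_\infty=k_\infty\exp(X(\chi)/L),\qquad\omega/dw_p=k_p\exp_p(X_p(\chi)/L),
\end{align*}
with $k_\infty,k_p\in K^1_\Q$.
By Proposition \ref{per}, the number $a$ is algebraic and $\Gamma(\chi)=t\,k_p/k_\infty$.
Every $k\in K^1_\Q$ satisfies $\tau(k)\equiv k^{\chi(\tau)}\bmod\mu_\infty$, and $t$ satisfies the same law under $\Phi_\tau$.
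\end{proof}

\begin{proof}[Proof of Corollaries \ref{crl1}, \ref{crl2}]
By Proposition \ref{key} we have $X_p(\chi)\in F_\fp$.
So $\tau$ fixes $\exp_p(X_p(\chi)/L)$ modulo $\mu_\infty$, and Corollary \ref{crl1} is the case $a=1$ of Theorem \ref{main}.

For Corollary \ref{crl2}, let $M_i$ be the Hodge structure of rank $1$ over $K_i$ which defines the pair $(\Omega,\Omega_p)$ for $K_i$, with compatible embeddings $\sigma$.
Comparing types, we see that $M_3\otimes_{K_3}M_3$ is isomorphic to the tensor product over $K_3$ of $M_1\otimes_{K_1}K_3$ and $M_2\otimes_{K_2}K_3$.
By \cite{De,Bl}, the periods therefore cancel in $\Gamma(\chi_3)^2/(\Gamma(\chi_1)\Gamma(\chi_2))$.
So $y$ is algebraic, and this quotient equals $y/\exp_p(Y_p)$.
The element $\tau$ acts on $K_3$ as the complex conjugation, so $\chi_i(\tau)=-1$ for $i=1,2,3$.
Theorem \ref{main} now gives $y\,\tau(y)\equiv\exp_p(2Y_p)\bmod\mu_\infty$.
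\end{proof}

\end{document}
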